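# Anharmonic lattice dynamics to all orders for particles in the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study classical point particles in $\mathbb R^2$ interacting through a finite-range pair potential with a narrow well, such as a truncated Lennard-Jones potential with large exponent. No reference lattice is imposed and all defects are allowed. We prove that, in the thermodynamic limit and at small pressure $P>0$, the Gibbs free energy per particle satisfies
$$g(T,P)=g_0(P)-T\log T+\sum_{j=1}^{L}g_j(P)T^j+O(T^{L+1}),\qquad T\to0,$$
for every $L$. The coefficients are those predicted by the lattice dynamics of a perfect triangular crystal. An analogous expansion holds for the Helmholtz free energy at every density below that of the crystal. As consequences we obtain the Dulong–Petit law for the enthalpy and Grüneisen's law of thermal expansion, each with corrections of every order.

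## 1 Introduction

The equilibrium properties of classical matter are encoded in the integrals
$$Z_{\Lambda,N}(T)=\frac1{N!}\int_{\Lambda^N}e^{-H(y)/T}\,dy,\qquad H(y)=\sum_{i<j}V(|y_i-y_j|).\tag{1.1}$$
At low temperature they are usually evaluated by lattice dynamics [4, 16]. One attaches each particle to a site of a perfect crystal, expands $H$ in the displacements, and applies Laplace's method. The Gaussian integral gives the phonon entropy, and the higher terms give the anharmonic corrections.

Laplace's method applies when $T\to0$ at fixed $N$. Thermodynamics requires the opposite order of limits, in which a typical configuration is far from every minimizer of $H$. Defects are expected at positive density, and dislocations prevent a global labeling of the particles by lattice sites. The phonon spectrum also has no gap, so a defect affects the vibrations at all distances.

In the plane, ground states are known to be triangular for potentials with a narrow well [11, 17, 20]; see [3] for a review. Much less is known about the free energy at positive temperature. Jansen, König and Metzger [14] determine it up to an error $O(T\log(1/T))$, which exceeds the phonon term. Jansen, König, Schmidt and Theil [15] prove the harmonic approximation for a one-dimensional chain, where the particles have a natural order. We are not aware of an earlier proof, even of the harmonic term, for a short-range continuum system in dimension two or higher.

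*In this paper we prove that lattice dynamics gives the free energy to all orders for a class of pair potentials in the plane.*

**Significance.** The theorem identifies the free energy of the full system (1.1), in which vacancies, dislocations, grain boundaries and voids compete with the perfect crystal. None of these contributes to any power of $T$. The proof also shows that every coefficient of the perturbation series has an infinite-volume limit.

### 1.1 Application in solid state physics

Two standard laws follow by differentiating the expansion. The configurational enthalpy per particle is $g_0+T+O(T^2)$, which is the Dulong–Petit law in integrated form. The thermal expansion is governed to first order by the pressure dependence of the phonon frequencies, which is Grüneisen's law. See Corollary 3.3.

### 1.2 Related work

For particles attached to a fixed lattice, Adams, Buchholz, Kotecký and Müller [1] prove a Cauchy–Born rule at low temperature. Shapeev and Luskin [19] obtain low-temperature expansions for a chain. Heydenreich, Merkl and Rolles [12] and Aumann [2] use geometric rigidity to study orientational order in crystal models with defects.

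Our proof uses several known ideas. Local lattice charts and the removal of close pairs follow Theil [20]. Restoring convexity with a null Lagrangian is taken from [8, 1], and the coupling of Langevin dynamics from Funaki and Spohn [9]. Differentiating in a mass at fixed mean field is the idea behind Wetterich's flow equation [21]. The expansion by Gaussian integration by parts is that of [6]; see also [10]. The new ingredient is Proposition 7.1, which compares the anharmonic free energy of an arbitrary defective crystal with that of the perfect one.

### Organization

Section 2 fixes notation, Section 3 states the result, and Section 4 reduces it to three lemmas. Sections 5 and 6 describe the defects and the fluctuations. Sections 7 and 8 prove the three lemmas, and Section 9 gives an example. Technical proofs are in the appendices.

## 2 Notation and conventions

We identify $\mathbb R^2$ with $\mathbb C$. Let $\mathbb A=\mathbb Z+e^{i\pi/3}\mathbb Z$, and let $\mathbb T=\mathbb A/M\mathbb A$ for a large integer $M$. The hexagon $\mathbb H_r\subset\mathbb A$ consists of the vertices within graph distance $r$ of $0$, with their edges and triangles. A *dart* is an oriented edge $d=(d^-,d^+)$. In $\mathbb A$ we write $\hat d=d^+-d^-$.

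In the proofs $T$ is small, and
$$\lambda=\log M,\quad \epsilon=\lambda^{-2},\quad\delta=\lambda^{-4},\quad\tau=\sqrt T,\qquad \log(1/T)\le\lambda\le T^{-1/15}.\tag{2.1}$$
Constants $c,C>0$ depend on $V$ and on the order of any expansion under consideration. In bounds written $O(\alpha)$ or $C\alpha$, the constant depends only on the range of $V$.

We use two standard inequalities.

**Brascamp–Lieb [5].** Suppose $u$ has density proportional to $e^{-\mathcal H}$, where $\mathcal H''\ge A$ for a constant matrix $A>0$. Then $\operatorname{Var}\langle b,u\rangle\le\langle b,A^{-1}b\rangle$. Applying this to linear tilts shows that $\langle b,u-\mathbb Eu\rangle$ is sub-Gaussian with the same variance bound.

**Geometric rigidity [7].** On a bounded Lipschitz domain in $\mathbb R^2$, every $H^1$ map $y$ admits a rotation $O$ with $\|\nabla y-O\|_{L^2}\le C\|\operatorname{dist}(\nabla y,SO(2))\|_{L^2}$. The constant is invariant under translations and dilations of the domain. We apply this to piecewise affine interpolations on hexagons.

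## 3 Statement of result

**Assumption 3.1.** The potential $V:(0,\infty)\to\mathbb R\cup\{+\infty\}$ is measurable and satisfies the following, with parameters $r_V\ge2$ and $\alpha>0$.

1. There is a closed interval $J\subset[1-\alpha,1+\alpha]$, with $1$ in its interior, on which $V$ is $C^\infty$ and $V''\ge1$. Moreover $V(1)=-1$, $V'(1)=0$, and $V\ge-9/10$ outside the interior of $J$.
2. $V\ge1/\alpha$ on $(0,0.95)$.
3. $|V|\le\alpha$ on $[1.05,\infty)$, and $V=0$ on $[r_V,\infty)$. On $[3/2,\infty)$ the potential is $C^\infty$, with $|V'|,|V''|\le\alpha$.

For small $\alpha$ such a potential is stable (Section 7.3). Let $\Xi_\Lambda=\sum_Ne^{\mu N/T}Z_{\Lambda,N}$. The pressure, the Helmholtz free energy per unit area, and the Gibbs free energy per particle are
$$p(T,\mu)=\lim_{\Lambda\uparrow\mathbb R^2}\frac{T\log\Xi_\Lambda}{|\Lambda|},\qquad f(T,\rho)=\sup_\mu\big(\mu\rho-p(T,\mu)\big),\qquad g(T,P)=\inf_{\rho>0}\frac{f(T,\rho)+P}{\rho}.$$
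The limit exists along squares. Below close packing, $f$ equals the canonical free energy defined by (1.1) [18].

For $0\le P\le\alpha$, the enthalpy per particle of the static lattice $a\mathbb A$ is
$$h(a)=\tfrac12\sum_{\omega\in\mathbb A\setminus0}V(a|\omega|)+\tfrac{\sqrt3}2Pa^2,\qquad a\in J.$$
We have $\|h-3V\|_{C^2(J)}=O(\alpha)$, and $|V'|\ge1/(10\alpha)$ at the ends of $J$. Hence $h$ has a unique minimizer $a_0=a_0(P)$, which lies in the interior of $J$. Set $g_0=h(a_0)=-3+O(\alpha)$.

Lattice dynamics starts from the periodic crystal, whose energy is
$$H^{\rm per}_a(\xi)=\tfrac12\sum_{x\in\mathbb T}\sum_{\omega\ne0}V(|a\omega+\xi_{x+\omega}-\xi_x|).$$
For fixed $M$, Laplace's method at $\xi=0$ and $a=a_0$ defines a formal series
$$\min_a\Big\{\tfrac{\sqrt3}2Pa^2-\frac T{M^2}\log\int e^{-[H_a^{\rm per}(\xi)+|\xi|^2/(2M^2)]/T}d\xi\Big\}\sim g_0-T\log T+\sum_{j\ge1}g_{j,M}(P)T^j.\tag{3.1}$$
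The small quadratic term removes the translation mode.

**Theorem 3.2.** *For every $r_V\ge2$ there is $\alpha>0$ such that the following holds under Assumption 3.1. The limits $g_j(P)=\lim_{M\to\infty}g_{j,M}(P)$ exist for all $j\ge1$ and $P\in[0,\alpha]$, and they are smooth on $(0,\alpha)$. For every $L\ge1$, as $T\to0$,*
$$g(T,P)=g_0(P)-T\log T+\sum_{j=1}^Lg_j(P)T^j+O(T^{L+1}),\tag{3.2}$$
*locally uniformly in $P\in(0,\alpha]$. For each fixed $0<\rho<2/(\sqrt3\,a_0(0)^2)$, the quantity $f(T,\rho)/\rho$ has the expansion on the right of (3.2) with $P=0$.*

The first coefficient is the phonon term
$$g_1=\tfrac12\big\langle\log\det\mathcal D\big\rangle-\log2\pi,\qquad\mathcal D(\mathbf k)=\sum_{\omega\ne0}(1-\cos\mathbf k\cdot\omega)\,\nabla^2\big[V(|\cdot|)\big](a_0\omega),\tag{3.3}$$
where the brackets denote the average over the Brillouin zone.

**Corollary 3.3.** *For $P\in(0,\alpha)$, the enthalpy and the area per particle satisfy*
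$$g-T\partial_Tg=g_0+T-\sum_{j=2}^L(j-1)g_jT^j+O(T^{L+1}),\qquad\partial_Pg=\tfrac{\sqrt3}2a_0^2+\sum_{j=1}^Lg_j'(P)T^j+O(T^{L+1}).$$
*Either one-sided derivative may be used.*

## 4 Proof outline

### 4.1 Key steps

The main task is to bound the partition function from above.

**Step 1: fixing the defects.** We work in a square of side $M^{1/3}$. We fix the combinatorial structure of the configuration and the positions of the particles near its $m$ defects. These data have entropy $O(\lambda^2m)$, while the defects cost energy at least $c\delta^2m$.

**Step 2: centering.** We expand the energy around the conditional mean configuration. After adding a null Lagrangian, the centered fluctuations have a convex energy.

**Step 3: comparison with the perfect crystal.** We add a mass term $\frac s2|u|^2$ and differentiate the free energy in $s$. The derivative is a sum of variances, each determined by a neighborhood of radius about $s^{-1/2}$. Only about $m/s$ of these neighborhoods contain a defect. Integrating in $s$ therefore loses $m$ times a power of $\lambda$, which the defect energy absorbs.

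**Step 4: expansion.** We expand the free energy of the perfect crystal. Every admissible $M$ approximates the same function $g$, and this forces the coefficients to converge.

### 4.2 Roadmap

In (6.8) we define the free energy $g_*=g_*(T,P,M)$ of a perfect reference crystal. It satisfies $g_*=g_0+o(1)$. The following lemmas hold under (2.1), uniformly in $P\in[0,\alpha]$.

**Lemma 4.1.** *We have $p(T,g_*)\le P+CM^{-1/3}$. Also, $p(T,-4)\le e^{-1/(2T)}$.*

**Lemma 4.2.** *There is $\rho_*=2/(\sqrt3a_0^2)+o(1)$ such that $p(T,\mu)\ge P+\rho_*(\mu-g_*)-C/M$ for all $\mu$.*

**Lemma 4.3.** *For every $L$ there is $C_L$ such that, if $T\le\lambda^{-C_L}$, then*
$$g_*=g_0-T\log T+\sum_{j=1}^Lg_{j,M}T^j+O\big(\lambda^{C_L}T^{L+1}+M^{-2}\big).$$
*Each $g_{j,M}$, and each of its derivatives in $P$, is bounded by a power of $\lambda$.*

*Proof of Theorem 3.2.* Lemmas 4.1 and 4.2 give
$$f(T,\rho)+P\ge g_*\rho-CM^{-1/3}\ \text{ for all }\rho,\qquad f(T,\rho_*)+P\le g_*\rho_*+C/M.$$
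Let $P>0$. Since $f(T,\rho)\ge-4\rho-e^{-1/(2T)}$, densities $\rho\le P/8$ do not affect the infimum defining $g$ when $T$ is small. Hence, locally uniformly in $P\in(0,\alpha]$,
$$g(T,P)=g_*+O(M^{-1/3}).\tag{4.1}$$
For $P=0$ and $\rho\le\rho_*$, use $p\ge0$ when $\mu\le g_*$ and Lemma 4.2 when $\mu\ge g_*$. This gives $f(T,\rho)\le g_*\rho+C/M$. Thus (4.1) holds at $P=0$ with $f(T,\rho)/\rho$ on the left.

Now let $M\le M'\le2M$ and $t=M^{-1/(3L+3)}$. Apply (4.1) and Lemma 4.3 to both $M$ and $M'$ at the temperatures $T=t,2t,\dots,Lt$. The left side of (4.1) does not depend on $M$, so
$$\Big|\sum_{j=1}^L(g_{j,M}-g_{j,M'})(lt)^j\Big|\le\lambda^Ct^{L+1},\qquad l=1,\dots,L.$$
Inverting a fixed Vandermonde matrix gives $|g_{j,M}-g_{j,M'}|\le\lambda^Ct^{L+1-j}$. For $L=4j$ this is $O(M^{-1/4})$. Summing over dyadic $M$, we find that $g_j$ exists and $g_{j,M}=g_j+O(M^{-1/4})$. Interpolation with the derivative bounds of Lemma 4.3 gives local convergence of all $P$-derivatives.

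Finally, take $M=\lceil T^{-4(L+2)}\rceil$, so that $\lambda=O(\log(1/T))$. Then (4.1) and Lemma 4.3 at order $L+1$ give (3.2). $\square$

*Proof of Corollary 3.3.* The pressure is jointly convex in $(T,\mu)$, so $g$ is concave in $T$ and in $P$. Its one-sided derivatives lie between the forward and backward difference quotients. Use the step $T^{L+2}$, and apply (3.2) at order $2L+3$. $\square$

## 5 Local energies and defects

### 5.1 The energy of a patch

Let $k=\lceil2r_V\rceil$, and let $K$ be the number of edges of $\mathbb H_k$. For $y:\mathbb H_k\to\mathbb C$, put $Dy=(y_{d^+}-y_{d^-})_d$. Let $\mathcal V$ be the real Euclidean space of these vectors. Put $\mathbf e=D(\mathrm{id})$ and $\mathcal C=\{z\mathbf e:|z|=a_0\}$.

The edge lengths $\ell\in\mathbb R^K$ embed the nearly regular, positively oriented maps $y$, modulo rigid motions, as a submanifold of $\mathbb R^K$. Composing with the nearest-point projection onto it, we can write
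$$\tfrac12\sum_{\omega\in\mathbb H_k,\,|\omega|>1}V(|y_\omega-y_0|)+\tfrac P3\sum_{\triangle\ni0}\operatorname{area}y(\triangle)=\Psi(\ell).$$
The function $\Psi$ is smooth on $J^K$, invariant under the six rotations of $\mathbb H_k$, and has $C^2$ norm $O(\alpha)$.

The function $W_0(\ell)=\frac3K\sum_eV(\ell_e)+\Psi(\ell)$ satisfies $W_0(a\mathbf 1)=h(a)$. The numbers $c_e=\partial_eW_0(a_0\mathbf 1)$ are $O(\alpha)$, and their sum is $h'(a_0)=0$. By symmetry they sum to zero over each of the three edge directions. Define
$$w(Dy)=W(\ell)=W_0(\ell)-g_0-\sum_ec_e(\ell_e-a_0).$$
For small $\alpha$ we have, on $J^K$,
$$W''\ge c,\qquad W(\ell)\ge c|\ell-a_0\mathbf 1|^2,\qquad W(a\mathbf 1)=h(a)-g_0.\tag{5.1}$$

### 5.2 Charts and complexes

Let $\Lambda$ be a square of side $M^{1/3}$. A configuration in $\Lambda$ is *separated* if all distances are at least $0.95$. It then has $N\le CM^{2/3}$ particles. A *bond* is a pair at distance less than $1.05$, and it is *tight* if its length lies in $J$. A *cell* is a triple of mutually bonded particles, oriented counterclockwise.

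In a separated configuration, two bonds at a particle make an angle greater than $2\pi/7$, bonds do not cross, and a cell contains no other particle. So each particle has at most six bonds, cells have disjoint interiors, and each dart has at most one cell on its left. A ball of radius $r\ge1$ in the bond graph contains at most $Cr^2$ particles.

A particle is *sixfold* if it has six bonds and all bonds among it and its neighbors are tight. Consecutive neighbors are then at distance at least $1-\alpha$, so the six angles are $\pi/3+O(\alpha)$. The particle is therefore surrounded by six cells with tight sides. It is *good* if, in addition, these twelve sides have lengths within $\delta$ of $a_0$.

All other particles are *bad*, and $m$ denotes their number. Let $r(x)$ be the graph distance from $x$ to the bad particles. It is finite, because an extreme point of a connected component is bad.

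A *chart* of radius $r$ at $x$ is a map $\phi$ from $\mathbb H_r$ to the particles, with $\phi(0)=x$, that sends counterclockwise triangles to cells. Given positions $y$, we write
$$\zeta(d)=(y_{\phi(d^+)}-y_{\phi(d^-)})/\hat d.$$

**Lemma 5.1.** *Suppose all particles at graph distance less than $r$ from $x$ are sixfold. Then there is a chart of radius $r$ at $x$, unique up to rotation of $\mathbb H_r$, and every path of length at most $r$ from $x$ lifts to it. If its bond lengths are within $t\le2\alpha$ of $a_0$, there is $z$ with $|z|=a_0$ such that*
$$\max_d|\zeta(d)-z|\le Ct\log(2+r).\tag{5.2}$$
*Here $C$ is absolute. The chart is injective when the right side is sufficiently small.*

In particular, charts of radius at most $r(x)$ are injective and satisfy (5.2) with right side $C\delta\lambda$.

The *complex* $G$ of a configuration consists of the set of bad particles and the list of oriented cells having a good vertex. It determines $r(x)$ and the charts just described. We distinguish three kinds of sites:

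- $x$ is *active* if $r(x)>k$;
- $x$ is *free* if $r(x)>2k$, and $n$ denotes the number of free sites;
- $x$ is *frozen* if it is not free. There are at most $Cm$ frozen sites.

The *patch* of an active site $x$ is a chart $\phi_x$ of radius $k$ at $x$. We write $Dy(x)=D(y\circ\phi_x)$. By symmetry, the choice among the six charts will not matter.

**Lemma 5.2.** *Every separated configuration in $\Lambda$ satisfies*
$$H+P|\Lambda|-g_0N\ge\sum_{x\text{ active}}w(Dy(x))+c\delta^2m.$$

**Lemma 5.3.** *At most $N!\,e^{C\lambda^2m}$ complexes arise from separated configurations of $N$ labeled particles in $\Lambda$ with $m$ bad particles.*

These three lemmas are proved in Appendix A.

## 6 Centered fluctuations

A *system* is either a complex or the torus $\mathbb T$. On the torus all $n=M^2$ sites are free and active. A displacement $u$ is a complex-valued function that vanishes at frozen sites.

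Let $\mathrm A(Dy)$ be the sum of the signed areas of the triangles $y(\triangle)$, $\triangle\subset\mathbb H_k$. This is a quadratic form on $\mathcal V$. In every system,
$$\sum_{x\text{ active}}\mathrm A(Du(x))=0.\tag{6.1}$$
Indeed, all cells with a free vertex lie in the same number of patches. Their signed areas $\frac12\operatorname{Im}(\bar u_1u_2+\bar u_2u_3+\bar u_3u_1)$ cancel bond by bond.

At $z\mathbf e\in\mathcal C$, the Hessian $w''$ is nonnegative with kernel $\mathbb R\,iz\mathbf e$, and $\mathrm A$ is positive on this kernel. So for a small fixed $\kappa>0$, the form $Q_F=w''(F)+\kappa\mathrm A''$ is uniformly positive definite for $F$ near $\mathcal C$.

Fix a smooth radial cutoff $\chi$ on $\mathcal V$, equal to $1$ on the unit ball and supported in the ball of radius $2$. For $\operatorname{dist}(F,\mathcal C)\le\epsilon$, define
$$\Gamma_F(\xi)=\chi(\xi/\epsilon)\big(w(F+\xi)-w(F)-w'(F)\xi-\tfrac12w''(F)[\xi,\xi]\big),$$
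$$U(F,\eta)=\tfrac12Q_F[\eta,\eta]+\tau^{-2}\Gamma_F(\tau\eta).$$
Then
$$w(F+\tau\eta)=w(F)+\tau w'(F)\eta+T\big(U(F,\eta)-\kappa\mathrm A(\eta)\big)\qquad\text{if }\tau|\eta|\le\epsilon.\tag{6.2}$$
For $j\le3$, the $j$th $\xi$-derivatives of $\Gamma_F$ and of its $F$-derivatives are $O(\min(|\xi|,\epsilon)^{3-j})$. Hence, for all $\eta$,
$$|\partial_\eta^2U-Q_F|\le C\epsilon,\qquad|\partial_\eta^3U|+|\partial_F\partial_\eta^2U|\le C,\qquad|\partial_F\partial_\eta U|+|\partial_F^2\partial_\eta U|\le C|\eta|.\tag{6.3}$$
In particular $c\le\partial_\eta^2U\le C$. Also, $U$ is unchanged when $F$ and $\eta$ are both multiplied by a phase, or both relabeled by a rotation of $\mathbb H_k$.

A *background* assigns to each active site a vector $F_x$ within $\epsilon$ of $\mathcal C$. Define
$$\mathcal H_s(u)=\sum_{x\text{ active}}U(F_x,Du(x))+\frac s2|u|^2,\qquad\Theta_s(F)=\max_b\Big\{-\log\int e^{-\mathcal H_s(u)+\langle b,u\rangle}du\Big\}.$$
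We allow $s\ge0$ on a complex and $s\ge M^{-2}$ on the torus. The maximizer $b$ is the unique tilt for which the measure $\pi_s\propto e^{-\mathcal H_s+\langle b,\cdot\rangle}$ has mean zero. Put $v_x=\mathbb E_{\pi_s}|u_x|^2$. The envelope theorem and the bound $0\le U\le C|\eta|^2$ give
$$\partial_s\Theta_s=\tfrac12\sum_xv_x,\qquad n\log\frac s{2\pi}\le\Theta_s\le n\log\frac{s+C}{2\pi}.\tag{6.4}$$

On a hexagon or torus of size $r$, the usual effective resistance estimate reads $|u_x-u_{x'}|^2\le C\log(2+r)\sum_d|u_{d^+}-u_{d^-}|^2$. On a complex, the chart of radius $r(x)$ at $x$ contains a frozen site. On the torus, the mass controls the average of $u$. In both cases the Brascamp–Lieb inequality gives
$$v_x\le\min(C\lambda,2/s),\qquad\mathbb E_{\pi_s}|Du(x)|^j\le C_j\quad(j\ge1).\tag{6.5}$$

For $M^{-2}\le s\le M^2$, set
$$\sigma=\min(\sqrt s,1),\qquad R=\lceil\lambda^2/\sigma\rceil.$$
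Thus $sv_x\le C\lambda\sigma^2$. Let $v(s,a)$ be the value of $v_x$ on the torus with constant background $a\mathbf e$. For this background $b=0$, by translation invariance and because the average of $u$ is an independent centered Gaussian.

The next two lemmas are proved in Appendix B.

**Lemma 6.1 (Locality).** *Suppose two systems contain copies of $\mathbb H_{2R}$ consisting of free sites, and their backgrounds agree on $\mathbb H_R$. Then the values of $v_x$ at the two centers differ by at most $e^{-c\lambda^2}$.*

**Lemma 6.2 (Response).** *Let $|a-a_0|\le\delta$. There are $\gamma:\mathbb T\to\mathcal V$ and $q:\mathbb T\to[0,\infty)$, with $\|\gamma\|_1\le C\sigma\lambda$ and $\|q\|_1\le C\lambda^3$, such that for every torus background $a\mathbf e+\varphi$ with $\max|\varphi|\le\epsilon/2$,*
$$\Big|sv_0-sv(s,a)-\sum_x\langle\gamma(x),\varphi(x)\rangle\Big|\le\sum_xq(x)|\varphi(x)|^2.$$

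Taking $\varphi$ constant shows that $v$ is differentiable in $a$, with
$$s\,\partial_av=\sum_x\langle\gamma(x),\mathbf e\rangle=O(\sigma\lambda).\tag{6.6}$$

We can now define the reference crystal. Put
$$\vartheta(a)=\log\frac{M^2}{2\pi}-\frac12\int_{M^{-2}}^{M^2}v(s,a)\,ds.$$
By (6.4) and (6.6), on the torus,
$$\Theta_{M^{-2}}(a\mathbf e)=M^2\vartheta(a)+O(1),\qquad|\vartheta|\le C\lambda,\qquad|\vartheta'|\le C\lambda^2.\tag{6.7}$$
Let
$$g_*=\min_{|a-a_0|\le\delta}\big\{h(a)+T\vartheta(a)\big\}-T\log T,\tag{6.8}$$
and let $a_*$ be a minimizer. Since $T\lambda^2\ll\delta$, it is an interior point, and
$$h'(a_*)+T\vartheta'(a_*)=0,\qquad|a_*-a_0|\le CT\lambda^2,\qquad|g_*-g_0|\le CT\lambda.\tag{6.9}$$

## 7 Proof of Lemma 4.1

### 7.1 Comparison with the perfect crystal

**Proposition 7.1.** *Let $G$ be a complex with $m\ge1$, and let $\tilde y$ assign positions to its sites. Suppose that at each active site $x$, the chart of radius $r(x)$ satisfies (5.2) for $\tilde y$, with right side $C\delta\lambda$. Let $\ell$ denote the bond lengths of $\tilde y$. For $|a-a_0|\le\delta$, put*
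$$\mathcal L=\sum_{d:\ d^-\text{ free}}(\ell_d-a),\qquad\mathcal E=\sum_{e\text{ in some patch}}(\ell_e-a)^2.$$
*Then*
$$\Theta_0(D\tilde y)\ge n\vartheta(a)+\tfrac16\vartheta'(a)\mathcal L-C\lambda^6(m+\mathcal E).$$

*Proof.* We show that for $M^{-2}\le s\le M^2$,
$$s\sum_{x\text{ free}}\big(v_x-v(s,a)\big)=\tfrac16s\,\partial_av\cdot\mathcal L+O\big(\lambda^5(m+\mathcal E)\big).\tag{7.1}$$
This suffices. Integrate (7.1) against $ds/(2s)$, and use the lower bound in (6.4) at $s=M^2$. The remaining interval $0\le s\le M^{-2}$ contributes at most $Cn\lambda M^{-2}\le1$.

*Sites near defects.* Call $x$ *far* if $r(x)>10R$, and *deep* if $r(x)>12R$. The number of sites that are not deep is $n_*\le CmR^2$. Each such site contributes $O(\lambda\sigma^2)$ to the left side of (7.1), for a total of $O(\lambda^5m)$. Moreover,
$$\sigma\lambda\sqrt{n_*\mathcal E}\le C\lambda^3(m+\mathcal E).\tag{7.2}$$
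So we may restrict the left side of (7.1) to far sites. By (6.6), (7.2) and Cauchy–Schwarz, we may also restrict $\mathcal L$ to darts based at deep sites. If there are no far sites we are done. Otherwise $R\le N$, so $\mathbb H_{2R}$ embeds in $\mathbb T$.

*Strain and rotation.* In a chart, let $z_x$ be the phase of $\sum_{d^-=x}\zeta(d)$, and put
$$\varepsilon(d)=\bar z_{d^-}\zeta(d)-a,\qquad\theta_{xx'}=\arg(z_{x'}/z_x).$$
A change of chart multiplies all $\zeta$ and $z$ by the same sixth root of unity. So $\varepsilon$ and $\theta$ do not depend on the chart, and $\theta_{xx'}=-\theta_{x'x}$. Rigidity of the six cells around each free site gives $\sum_{d^-\text{ free}}|\varepsilon(d)|^2\le C\mathcal E$.

Let $\mathsf m$ be a rotation-invariant function on the darts of $\mathbb H_{R+k}$. Write $\mathsf m_x$ for its transport to $G$ by a chart at a far site $x$. We claim that
$$\sum_{x\text{ far}}\sum_d|\mathsf m_x(d)|\big(|\varepsilon(d)|^2+\theta_{x,d^-}^2\big)\le C\|\mathsf m\|_1\mathcal E.\tag{7.3}$$
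For fixed $x'$ we have $\sum_x\sum_{d^-=x'}|\mathsf m_x(d)|\le\|\mathsf m\|_1$, which handles the terms with $\varepsilon$.

For the terms with $\theta$, choose a maximal $R$-separated set of far sites. The charts of radius $4R$ at these sites have bounded overlap, by the volume bound for balls. In each chart, geometric rigidity gives a phase $z$ with $\sum_x|z_x-z|^2\le C\sum_e(\ell_e-a)^2$, the sums running over its interior sites and its bonds. Since $\theta_{xx'}^2\le C|z_x-z|^2+C|z_{x'}-z|^2$, the claim follows.

*Linearization.* Fix a far site $x$ and a chart at $x$. Give the torus the background $\bar z_xD\tilde y$ on $\mathbb H_R$ and $a\mathbf e$ elsewhere. On $\mathbb H_R$, its difference from $a\mathbf e$ has components $\hat d\,(\bar z_x\zeta(d)-a)$. These are $O(\delta\lambda)=o(\epsilon)$, and
$$\bar z_x\zeta(d)-a=\varepsilon(d)+ia\theta_{x,d^-}+O\big(|\varepsilon(d)|^2+\theta_{x,d^-}^2\big).$$
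Apply Lemmas 6.1 and 6.2, collect the terms belonging to each dart, and average over the six charts at $x$. The result is
$$\begin{aligned}sv_x-sv(s,a)={}&\operatorname{Re}\sum_d\gamma_x(d)\big(\varepsilon(d)+ia\theta_{x,d^-}\big)\\&+O\Big(\sum_dq_x(d)\big(|\varepsilon(d)|^2+\theta_{x,d^-}^2\big)+M^{-2}\Big).\end{aligned}\tag{7.4}$$
Here $\gamma$ and $q$ now denote rotation-invariant functions on the darts of $\mathbb H_{R+k}$, complex and nonnegative respectively. They do not depend on $x$, and they obey the $\ell^1$ bounds of Lemma 6.2. By (7.3), the errors in (7.4) sum to $O(\lambda^3\mathcal E+1)$.

Let $\gamma_{\rm tot}=\sum_d\gamma(d)$. Compare the torus backgrounds $(a+t)\mathbf e$ and $(a+t1_{\mathbb H_R})\mathbf e$ at $t=M^{-3}$. Lemmas 6.1 and 6.2 give
$$\operatorname{Re}\gamma_{\rm tot}=s\,\partial_av+O(M^{-2}).\tag{7.5}$$

*The strain term.* If $d^-$ is deep, then $\sum_{x\text{ far}}\gamma_x(d)$ is the sum of $\gamma$ over all darts of one direction. It equals $\gamma_{\rm tot}/6$. The darts based at other sites contribute $O(\sigma\lambda\sqrt{n_*\mathcal E})$ in total.

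By the choice of $z_{x'}$, the sum $\sum_{d^-=x'}\varepsilon(d)$ is real. It equals $\sum_{d^-=x'}\big(\ell_d-a+O(|\varepsilon(d)|^2)\big)$. By (7.2) and (7.5), the terms with $\varepsilon$ in (7.4) therefore sum to the right side of (7.1).

*The rotation term.* Put $\beta(x,x')=\operatorname{Re}\sum_{d^-=x'}ia\gamma_x(d)$. If both sites are far, then $\beta(x,x')=\beta(x',x)$, because a lattice rotation by $\pi$ exchanges them. Since $\theta$ is antisymmetric, these pairs cancel in $\sum\beta(x,x')\theta_{xx'}$.

In each remaining pair, $x$ is far but not deep. By Cauchy–Schwarz and (7.3), these pairs contribute at most
$$C(n_*\|\gamma\|_1)^{1/2}(\|\gamma\|_1\mathcal E)^{1/2}\le C\sigma\lambda\sqrt{n_*\mathcal E}.$$
Together with (7.2), this proves (7.1). $\square$

### 7.2 The integral over one complex

Fix a complex $G$ and the positions of its frozen particles. Let $\Omega$ be the set of positions of the free particles that give a separated configuration in $\Lambda$ with complex $G$. We claim that
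$$I:=\int_\Omega\exp\Big(-\frac1T\sum_{x\text{ active}}w(Dy(x))\Big)dy\le\exp\Big(-\frac{n(g_*-g_0)}T+C\lambda^6m\Big).\tag{7.6}$$

Assume $I>0$. Let $\tilde y$ be the mean of $y$ under the normalized integrand, and write $y=\tilde y+\tau u$ and $F=D\tilde y$.

The chart of radius $r(x)$ at an active site contains a bond with both ends frozen. So (5.2) holds there, with right side $C\delta\lambda$, for one $z$ common to all $y\in\Omega$. It then holds for $\tilde y$ as well. Thus Proposition 7.1 applies, and $\tau|Du(x)|\le C\delta\lambda\le\epsilon$ on $\Omega$.

By (6.1) and (6.2), on $\Omega$ we have
$$\frac1T\sum_xw(Dy(x))=\frac1T\sum_xw(F_x)+\mathcal H_0(u)+(\text{a linear function of }u).$$
Since $u$ has mean zero, Jensen's inequality shows that replacing this linear function by any other cannot decrease the integral. Choose the one that defines $\Theta_0$, and then extend the integral to all $u$. This gives
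$$\log I\le n\log T-\frac1T\sum_xw(F_x)-\Theta_0(F).\tag{7.7}$$

Now take $a=a_*$. The uniform convexity in (5.1) gives
$$\sum_xw(F_x)\ge n\big(h(a)-g_0\big)+\tfrac16h'(a)\mathcal L+c\mathcal E-C|a-a_0|\sqrt{m\mathcal E}.\tag{7.8}$$
To check the linear term, note that a bond with two free ends appears twice in $\mathcal L$. Its coefficients $\partial_eW(a\mathbf 1)$, summed over the patches containing it, total $h'(a)/3$. There are $O(m)$ other bonds, and their coefficients are $O(|a-a_0|)$.

Insert (7.8) and Proposition 7.1 into (7.7). The terms with $\mathcal L$ cancel by (6.9). The terms with $\mathcal E$ total at most $(C\lambda^6-c/T)\mathcal E\le0$. This proves (7.6).

### 7.3 Summation

Let $\Xi^{\rm sep}$ and $p^{\rm sep}$ refer to separated configurations only. Combine Lemmas 5.2 and 5.3 with (7.6). The frozen particles contribute a factor $(|\Lambda|e^{(g_*-g_0)/T})^{N-n}\le e^{C\lambda m}$. Since $\delta^2/T\ge\lambda^7$,
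$$e^{-P|\Lambda|/T}\,\Xi_\Lambda^{\rm sep}(T,g_*)\le1+\sum_{1\le N\le CM^{2/3}}\ \sum_{m\ge1}e^{(C\lambda^6-c\lambda^7)m}\le2.$$
Tile a large square by copies of $\Lambda$. The interaction between different tiles is at least $-CM^{1/3}$ per tile. Hence $p^{\rm sep}(T,g_*)\le P+CM^{-1/3}$.

It remains to allow close pairs. In a configuration that is not separated, choose a particle with the largest number $j\ge1$ of others at distance less than $0.95$. Every set of diameter less than $0.95$ holds at most $j+1$ particles. So at most $Cj$ particles lie within range of the chosen one, where $C$ depends only on $r_V$. Its interaction energy is at least $j(1/\alpha-C)\ge0$.

Removing such particles one at a time leaves a separated configuration and does not increase the energy. Summing over the removed set gives
$$p(T,\mu)\le p^{\rm sep}(T,\mu)+Te^{\mu/T}.$$
At $\mu=g_*<-2$ the last term is negligible, which proves the first assertion of Lemma 4.1.

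The same removal shows that $H\ge-(3+C\alpha)N\ge-7N/2$ for every configuration. This gives stability and $p(T,-4)\le Te^{-1/(2T)}$. $\square$

## 8 Proofs of Lemmas 4.2 and 4.3

On the torus, suppose that $\tau|Du(x)|\le\epsilon$ for all $x$. Then
$$H_a^{\rm per}(\tau u)+\tfrac{\sqrt3}2Pa^2M^2=\sum_x\big(w(a\mathbf e+\tau Du(x))+g_0\big)=M^2h(a)+T\sum_xU(a\mathbf e,Du(x)).\tag{8.1}$$
For the first equality, each bond receives total weight one, the terms with $c_e$ cancel, and the total area is fixed. The second follows from (6.1), (6.2) and $\sum_xDu(x)=0$.

*Proof of Lemma 4.2.* Take $a=a_*$ and $s=M^{-2}$. Under $\pi_s$, each $u_x$ is centered and sub-Gaussian with variance bound $C\lambda$. The event $\tau\max|u_x|\le c\epsilon$ therefore fails with probability at most $CM^2e^{-c\epsilon^2/(T\lambda)}\le1/2$.

On this event, place particles at $ax+\tau u_x$, with $x$ ranging over an $M\times M$ rhombus in $\mathbb A$. Their energy is $H_a^{\rm per}(\tau u)+O(M)$. Different labelings give disjoint sets of configurations, which cancels the factorial in (1.1). By (8.1) and (6.7), these configurations have total grand canonical weight at least
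$$\exp\Big(\frac1T\Big[(\mu-g_*)M^2+\tfrac{\sqrt3}2Pa^2M^2-CM\Big]\Big).$$
Tile the plane by rhombi of side $aM+C$, with $C$ so large that blocks in different tiles do not interact. The lemma follows with $\rho_*=2M^2/(\sqrt3(aM+C)^2)$. $\square$

*Proof of Lemma 4.3.* Take $s=M^{-2}$ and the constant background $F=a\mathbf e$. Keep $M$ fixed and regard $\tau\in[-1,1]$ as a variable. The bounds (6.3) and (6.5) hold throughout this range.

Write $\eta=Du$ and $\mathcal K=D(D^*Q_FD+s)^{-1}D^*$. By (B.1), the absolute row sums of $\mathcal K$ are $O(\lambda)$. The identity $\partial\mathcal K=-\mathcal K(\partial Q_F)\mathcal K$ bounds the row sums of its derivatives in $a$ and $P$ by powers of $\lambda$.

Let $\mathcal N(x)=\tau^{-1}\Gamma_F'(\tau\eta(x))$. For a polynomial $\Phi$ in the real components $\eta_i$, Gaussian integration by parts gives
$$\mathbb E[\eta_i\Phi]=\sum_j\mathcal K_{ij}\,\mathbb E[\partial_j\Phi-\Phi\,\mathcal N_j].\tag{8.2}$$
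By Taylor's theorem, $\mathcal N(x)$ is a sum of terms $\tau^l\mathcal P_l(\eta(x))$, $1\le l<l_0$, plus an error $O(\lambda^C|\tau|^{l_0}|\eta(x)|^{l_0+1})$. The $\mathcal P_l$ are polynomials that do not depend on the cutoff.

It follows that the expectation of every monomial in $\eta$ has an expansion in $\tau$ with remainder $O(\lambda^C|\tau|^{l_0})$, uniformly in the sites involved. Its coefficients and their derivatives in $a$ and $P$ are bounded by powers of $\lambda$. To see this, induct on $l_0$ and, for fixed $l_0$, on the degree. The case $l_0=0$ is (6.5). In (8.2), the first term lowers the degree and the second gains a factor $\tau$.

We have $M^{-2}\partial_\tau\Theta_s=\mathbb E\,\partial_\tau U(F,\eta(0))$. Expand $\partial_\tau U$ in the same way and integrate from $\tau=0$, where $\Theta_s$ is a Gaussian determinant. Odd powers vanish by the symmetry $(\tau,u)\mapsto(-\tau,-u)$. With (6.7), we obtain
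$$\vartheta(a)=\sum_{j=0}^{L-1}b_j(a)T^j+O(\lambda^CT^L+M^{-2}).$$
The $b_j$ and their derivatives are again bounded by powers of $\lambda$.

For $|T|\le\lambda^{-C_L}$, the function $h+\sum_jb_jT^{j+1}$ is uniformly convex on $|a-a_0|\le\delta$ and has an interior minimum. By the implicit function theorem, the minimum value is smooth in $(T,P)$, with derivatives bounded by powers of $\lambda$. Taylor's theorem now gives the asserted expansion. By (8.1), its coefficients are those of (3.1). $\square$

In particular, $g_{1,M}=b_0(a_0)=\frac1{2M^2}\sum_{\mathbf k}\log\det(\mathcal D(\mathbf k)+M^{-2})-\log2\pi$. Since $c|\mathbf k|^2\le\mathcal D(\mathbf k)\le C|\mathbf k|^2$, these Riemann sums converge to (3.3).

## 9 Comparison to the literature and an example

At fixed low density, the estimate of [14], recalled in [13, Section 3], gives $f/\rho=g_0(0)+O(T\log(1/T))$. It applies to a much larger class of potentials than ours. For our class, Theorem 3.2 identifies the coefficient of $T\log T$ and every later term. The case $L=1$ is a planar counterpart of the Gaussian approximation of the free energy in [15]. In contrast to [1], the neighbors of a particle are not prescribed.

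The proof gives more than a power series. Taking $M=\lfloor\exp(T^{-1/15})\rfloor$ in (4.1) shows that $g$ differs from the free energy of the reference crystal by $O(\exp(-T^{-1/15}/3))$.

**Example: Lennard-Jones potentials.** Let $V(r)=(r^{-2\nu}-2r^{-\nu})\chi_0(r)$, where $\chi_0$ is a fixed smooth cutoff equal to $1$ on $(0,3/2]$ and to $0$ on $[r_V,\infty)$. Take $J=\{V\le-9/10\}$. With $t=r^{-\nu}$, this is the interval $(t-1)^2\le1/10$, which has length $O(1/\nu)$. On it,
$$V''=2\nu tr^{-2}\big((2\nu+1)t-\nu-1\big)\ge1$$
for large $\nu$. The core grows and the tail decays exponentially in $\nu$. So Assumption 3.1 holds for all sufficiently large $\nu$.

We do not cover the classical exponent $\nu=6$, potentials of infinite range, or three dimensions. We also make no claim about long-range order.

## Appendix A. Geometric proofs

*Proof of Lemma 5.1.* Choose one of the six charts of radius $1$. Suppose the chart has been built on $\mathbb H_j$, with $j<r$. Each boundary vertex $\omega$ is mapped to a sixfold particle, and the triangles of $\mathbb H_j$ at $\omega$ form a connected fan. So $\phi$ extends uniquely to the six triangles at $\omega$.

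A new vertex has either one neighbor in $\mathbb H_j$ or two adjacent ones. In the second case, both extensions send it to the third vertex of the same cell. This proves existence and uniqueness. Paths lift because $\phi$ is bijective on the neighbors of each interior vertex.

The gradient of the piecewise affine interpolation of $y\circ\phi$ is within $Ct$ of $a_0SO(2)$. Given a triangle, shrink the hexagon toward its barycenter by successive factors of $2$. After $O(\log(2+r))$ steps it lies inside the triangle. Geometric rigidity assigns a rotation to each of these hexagons, and consecutive rotations differ by at most $Ct$. This proves (5.2). Finally, a Lipschitz map on a convex set is injective if its gradient is uniformly close to a fixed rotation. $\square$

*Proof of Lemma 5.2.* In this proof constants depend only on $r_V$. Call $x$ *regular* if all particles within graph distance $k$ of it are sixfold. Let $m_0$ count the other particles.

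A regular particle has a chart of radius $k$ lying within $O(\alpha)$ of a rigid copy of $\mathbb H_k$. Each point within distance $r_V$ of $y_x$ is within $0.6$ of a particle of this chart. By separation, the chart contains every particle that interacts with $x$.

Thus, at a regular particle, $\Psi$ is half of its interaction with non-bonded particles plus $P/3$ times the area of its six cells. For any other particle, the non-bonded interaction is $O(\alpha)$. The cells have total area at most $|\Lambda|$. For the bonds,
$$\sum_{\rm bonds}V+3N=\sum_{\rm bonds}(V+1)+\tfrac12\sum_x(6-\deg x)\ge\sum_{\rm tight}(V+1)+cm_0.$$
The inequality holds because each non-regular particle is within bounded distance of a non-tight bond or a particle of degree less than six.

If a bond lies in the chart of a regular particle $x$, then $y_x$ is within $O(\alpha)$ of one of $K/3$ points determined by that bond. So the bond lies in at most $K/3$ such charts. If all particles within graph distance $3k$ of the bond are regular, then all $K/3$ charts occur and the corresponding $c_e$ sum to zero. There are $O(m_0)$ other bonds.

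Since $c_e=O(\alpha)$ and $g_0+3=O(\alpha)$, we conclude that
$$H+P|\Lambda|-g_0N\ge\sum_{x\text{ regular}}w(Dy(x))+(c-C\alpha)m_0.$$
Every active particle is regular and good. Every bad regular particle has $w\ge c\delta^2$, by (5.1). The lemma follows. $\square$

*Proof of Lemma 5.3.* Divide the good particles into $O(\lambda)$ classes $2^j\le r(x)<2^{j+1}$. For $j\le4$, place a chart of radius $1$ at each particle. For $j\ge5$, choose a maximal subset with mutual distances greater than $2^{j-4}$, and place charts of radius $2^{j-3}$ there. Together these charts cover exactly the cells of the complex.

Each class needs $O(m)$ charts. This is clear for $j\le4$. For $j\ge5$, the balls of radius $2^{j-5}$ around the centers are disjoint, and each contains at least $c4^j$ particles. They lie within distance $2^{j+2}$ of the bad set, where there are at most $Cm4^j$ particles.

Two charts that meet have comparable radii, since $r(x)$ is $1$-Lipschitz. The same volume comparison then shows that each chart meets $O(1)$ others.

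Consider two charts that meet. If both have radius $1$, there are $O(1)$ possible identifications between their vertices. Otherwise both are restrictions of the injective chart of radius $r(x)$ at the center $x$ of the larger one. The identification is then given by a lattice isometry, for which there are at most $e^{C\lambda}$ choices.

The radii, the list of meeting pairs and the identifications therefore have at most $e^{C\lambda^2m}$ possible values. They determine the cells up to relabeling. It remains to choose the bad set, in at most $N^m$ ways, and the labels, in at most $N!$ ways. $\square$

## Appendix B. Locality and response

*Proof of Lemma 6.1.* In each system, run the stationary dynamics
$$du=-(\nabla\mathcal H_s(u)-b)\,dt+\sqrt2\,dB,$$
using the same Brownian motions on $\mathbb H_{2R}$. Let $\Delta$ be the difference of the two solutions there. Then $\mathbb E\Delta=0$. On a patch centered in $\mathbb H_R$, the difference of the two values of $\partial_\eta U$ is $\mathsf aD\Delta$, for a symmetric matrix $c\le\mathsf a\le C$.

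Let $|x|$ denote graph distance from the center. For a small constant $c_1>0$, put
$$\psi(x)=(e^{-c_1\sigma|x|}-\psi_0)_+,\qquad\psi_0=e^{-c_1\sigma(R-k)}.$$
On a patch, let $\psi_-$ be the minimum of $\psi$ and $o$ its oscillation. Then $o\le Cc_1\sigma(\psi_-+\psi_0)$, and
$$D(\psi^2\Delta)=\psi_-^2D\Delta+O\big((\psi_-o+o^2)\max|\Delta|\big).$$
Young's inequality gives $\langle D(\psi^2\Delta),\mathsf aD\Delta\rangle\ge-Co^2\max|\Delta|^2$.

When we differentiate $\mathbb E|\psi\Delta|^2$, the tilts drop out because $\mathbb E\Delta=0$. Using (6.5), we obtain
$$\tfrac12\tfrac d{dt}\mathbb E|\psi\Delta|^2\le-s\,\mathbb E|\psi\Delta|^2+Cc_1^2\sigma^2\big(\mathbb E|\psi\Delta|^2+\psi_0^2R^2\lambda\big).$$
Since $\sigma^2\le s$, a small choice of $c_1$ gives $\limsup_{t\to\infty}\mathbb E|\Delta_0|^2\le C\psi_0^2R^2\lambda\le e^{-c\lambda^2}$. Both marginals are stationary, so the lemma follows from Cauchy–Schwarz and (6.5). $\square$

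For the next proof we need two kernel bounds. On the torus, put $Q=Q_{a\mathbf e}$ and $\mathsf C=(D^*QD+s)^{-1}$. Let $\mathsf J$ and $\mathsf K$ be the matrices, indexed by sites, whose entries are twice the norms of the blocks of $\mathsf CD^*$ and $D\mathsf CD^*$. Then
$$\sum_{x'}\mathsf J(x,x')\le C/\sqrt s,\qquad\sum_{x'}\mathsf K(x,x')\le C\lambda.\tag{B.1}$$

To prove this, let $\hat A(\mathbf k)$ be the symbol of $D^*QD$ on $\mathbb A$. It is a Hermitian trigonometric polynomial with $c|\mathbf k|^2\le\hat A\le C|\mathbf k|^2$ on the Brillouin zone. Consider the multipliers $e^{-t\hat A}\hat D^*$ and $\hat De^{-t\hat A}\hat D^*$, and index them by $j=1,2$. Their derivatives of order $l\le2$ are bounded by $C(1+t)^{(l-j)/2}e^{-ct|\mathbf k|^2}$.

By Plancherel and Cauchy–Schwarz with the weight $1+|x|^2/(1+t)$, their kernels have $\ell^1$ norm at most $C(1+t)^{-j/2}$. Periodization does not increase this norm. Integrating against $e^{-st}dt$ gives (B.1).

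*Proof of Lemma 6.2.* Put $\mathcal N(\varphi,\eta)=\partial_\eta U(a\mathbf e+\varphi,\eta)-Q\eta$. Then $\nabla\mathcal H_s=\mathsf C^{-1}u+D^*\mathcal N$, and $|\partial_\eta\mathcal N|\le C\epsilon$. The equation
$$du=-\mathsf C(\nabla\mathcal H_s(u)-b)\,dt+\sqrt{2\mathsf C}\,dB$$
has invariant law $\pi_s$ and is contractive in the norm defined by $\mathsf C^{-1}$. So it has a stationary solution driven by a given two-sided Brownian motion.

Let $u$ and $u^0$ be these solutions for the backgrounds $a\mathbf e+\varphi$ and $a\mathbf e$, with the same noise. Put $Y=\mathcal N(\varphi,Du)-\mathcal N(0,Du^0)$. Variation of constants and $\mathbb Eu=\mathbb Eu^0=0$ give
$$u-u^0=\mathcal SY,\qquad\mathcal SY(t):=-\int_0^\infty e^{-t'}\,\mathsf CD^*(Y-\mathbb EY)(t-t')\,dt'.$$
Write $|Y|_l(x)=\sup_t\|Y(t,x)\|_{L^l}$. For any process $Y$, we have $|\mathcal SY|_l\le\mathsf J|Y|_l$ and $|D\mathcal SY|_l\le\mathsf K|Y|_l$ at every site. Since $\epsilon\lambda\to0$, the matrix $\mathsf G=\sum_{j\ge0}(C\epsilon\mathsf K)^j$ has row sums at most $2$.

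By (6.3) and (6.5), $|Y|_4\le C\epsilon\mathsf K|Y|_4+C|\varphi|$. Hence
$$|Y|_4\le C\mathsf G|\varphi|.\tag{B.2}$$
Taylor's theorem at $(0,Du^0)$ gives
$$Y=\partial_\varphi\mathcal N\,\varphi+\partial_\eta\mathcal N\,D\mathcal SY+Z,\qquad|Z|\le C(1+|Du^0|)|\varphi|^2+C|D\mathcal SY|^2.$$
By (B.2) and Cauchy–Schwarz, $|Z|_2\le C(1+\lambda\mathsf K\mathsf G)|\varphi|^2$.

Invert $1-\partial_\eta\mathcal N\,D\mathcal S$ by its Neumann series. This gives $Y=Y'+Y''$, where $Y'$ is linear in $\varphi$ and
$$|Y'|_2\le C\mathsf G|\varphi|,\qquad|Y''|_2\le\mathsf G|Z|_2.$$
At the origin,
$$sv_0-sv(s,a)=2s\,\mathbb E\langle u^0_0,(\mathcal SY')_0\rangle+2s\,\mathbb E\langle u_0^0,(\mathcal SY'')_0\rangle+s\,\mathbb E|(\mathcal SY)_0|^2.$$
We have $\sqrt s\,\|u_0^0\|_{L^2}\le C\sigma\sqrt\lambda$ by (6.5), and $\sqrt s\,\mathsf J$ has bounded row sums by (B.1). So the first term is a linear functional of $\varphi$ whose coefficients have $\ell^1$ norm at most $C\sigma\sqrt\lambda$. The other two terms are bounded by $\sum_xq(x)|\varphi(x)|^2$, where $q$ does not depend on $\varphi$ and $\|q\|_1\le C\lambda^{5/2}$. $\square$
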